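\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\bi{\mathbf i}
\def\bj{\mathbf j}

\begin{document}

\title[Hausdorff--Young inequalities for mixed states]{Sharp
Hausdorff--Young inequalities for mixed states\\ and related entropy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the Schatten norm inequality
$\|f(x)g(D)\|_r\leq C\|f\|_p\|g\|_p$ on $\R^n$ for all exponents, and show
that for $2<p<r<\infty$ only Gaussian functions are extremal. This is the
sharp Hausdorff--Young inequality for mixed states. Its endpoints $r=p$ and
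$r=\infty$ are the Kato--Seiler--Simon and Babenko--Beckner inequalities.
More generally, we extend Lieb's theorem on Gaussian kernels to Schatten
classes. The main step is the multiplicativity of such constants under tensor
products, which holds for arbitrary operators. As limit cases we obtain a
sharp form of the Golden--Thompson inequality, and the least possible sum of
the position and momentum entropies of a state of given von Neumann entropy.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X$ and $Y$ be $\sigma$-finite measure spaces and $K$ a bounded operator
from $L^2(Y)$ to $L^2(X)$. We write $\tau$ for the trace and
$\|T\|_r=\tau(|T|^r)^{1/r}$ for the Schatten norms, and we identify a function
with the multiplication by it. In the terminology of Rumin \cite{Rumin11}, a
\emph{state} is a positive trace class operator
$\rho=\sum_j\lambda_j\Pi_{e_j}$ on $L^2(X)$. It defines a measure
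$\nu_\rho(\Omega)=\tau(\chi_\Omega\rho\chi_\Omega)$, whose density
$\sum_j\lambda_j|e_j|^2$ is the \emph{density} of $\rho$.

\begin{defn}
Given $1\leq p,q<\infty$ and $2\leq r\leq\infty$, let $C(K)\in[0,+\infty]$ be
the smallest constant such that
\begin{equation}\label{eq:def}
  \|fKg\|_r\leq C(K)\,\|f\|_p\,\|g\|_q
\end{equation}
for all bounded $f\in L^p(X)$ and $g\in L^q(Y)$.
\end{defn}

When $C(K)$ is finite, $fKg$ is defined on all of $L^p\times L^q$ by
continuity. Its singular values depend only on $|f|$ and $|g|$. For
$r=\infty$ and $p,q\geq2$, H\"older's inequality identifies $C(K)$ with a norm
of $K$ between two Lebesgue spaces, so that \eqref{eq:def} is a statement
about pure states. For finite $r$ it is dual to a bound on the densities of
mixed states. We compute $C(K)$ for the Fourier transform, and reduce it to a
finite dimensional problem for other Gaussian kernels.

\subsection{The Fourier transform in Schatten classes}

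On $\R^n$ we use $\widehat u(\xi)=\int e^{-ix\cdot\xi}u(x)\,dx$, and all norms
and densities in the variable $\xi$ refer to $d^*\xi=(2\pi)^{-n}d\xi$. Let
$D=-i\nabla$. If $K$ is the inverse Fourier transform, then
$\|fKg\|_r=\|f(x)g(D)\|_r$.

\begin{thm}\label{thm:fourier}
Let $2<p<r<\infty$. Let $s$ be the positive solution of
$2\tanh(rs/2)=p\tanh s$, and set
\begin{equation}\label{eq:constant}
  C_{p,r}=\frac{(p\sinh s)^{1/p}}{\bigl(2\sinh(rs/2)\bigr)^{1/r}}\,.
\end{equation}

$\bullet$ For all $f,g\in L^p(\R^n)$, one has
\begin{equation}\label{eq:HY}
  \|f(x)g(D)\|_r\leq C_{p,r}^{\,n}\,\|f\|_p\,\|g\|_p\,.
\end{equation}

$\bullet$ Non-zero functions give equality if and only if, up to translations
and constant factors, $|f|=e^{-\langle Ax,x\rangle/2}$ and
$|g|=e^{-\langle B\xi,\xi\rangle/2}$, where $A$ and $B$ are positive definite
and $AB=(\sinh s)^2\,\mathrm{Id}$.
\end{thm}

With the constant $1$, the inequality \eqref{eq:HY} holds for
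$2\leq p\leq r$. This is the Kato--Seiler--Simon inequality
\cite[Thm.~4.1]{Simon}, and it is sharp when $p=r$ or $p=2$. For $r=\infty$,
\eqref{eq:HY} is equivalent to the Hausdorff--Young inequality on $L^a$, with
$1/a=1/2+1/p$. Its best constant was found by Babenko \cite{Babenko} for even
$a'$ and by Beckner \cite{Beckner} in general, and its extremals by Lieb
\cite{Lieb}. Beckner's constant is recovered from \eqref{eq:constant} as
$r\to\infty$. There are no other exponents to consider, see
\S\ref{sec:constant}.

When $r$ is an even integer and $p\leq4$, one can also expand the trace and
combine Beckner's inequality with that of Brascamp and Lieb \cite{BL}. We know
of no earlier sharp result for the remaining exponents $2<p<r<\infty$.

In terms of densities, Theorem~\ref{thm:fourier} reads as follows.

\begin{cor}\label{cor:orthonormal}
Let $2<p<r<\infty$, $f\in L^p(\R^n)$, $(u_j)$ orthonormal in $L^2(\R^n)$ and
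$\lambda_j\geq0$. Then
\[
  \Bigl\|\sum_j\lambda_j\,|\widehat{fu_j}|^2\Bigr\|_{p/(p-2)}
  \leq C_{p,r}^{\,2n}\,\|f\|_p^2\,\|\lambda\|_{\ell^{r/(r-2)}}\,,
\]
and the constant is the best possible.
\end{cor}

\subsection{Gaussian kernels}

Lieb \cite{Lieb} proved that, in a wide range of exponents, the norm of a
Gaussian kernel between Lebesgue spaces can be computed on Gaussian functions.
The same principle holds in Schatten classes. By a \emph{centered Gaussian} we
mean a positive multiple of $e^{-\langle Ax,x\rangle/2}$ with $A$ real and
positive definite.

\begin{thm}\label{thm:gaussian}
Let $K:L^2(\R^m)\to L^2(\R^n)$ be a bounded operator with kernel
$e^{-Q(x,y)}$, where $Q$ is a complex quadratic form with
$\operatorname{Re}Q\geq0$. Suppose that
\begin{equation}\label{eq:range}
  2<p,q<\infty\,,\qquad 2\leq r<\infty\,,\qquad \frac1p+\frac1q>\frac1r\,.
\end{equation}
Then $C(K)$ is the supremum of $\|fKg\|_r/(\|f\|_p\|g\|_q)$ over centered
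Gaussians $f$ and $g$. This supremum is attained if $\operatorname{Re}Q$ is
positive definite.
\end{thm}

Up to constant factors, this covers the Fourier transform, the heat and
Schr\"odinger propagators, and Mehler's kernel.

\subsection{Tensor products}

The proofs of Beckner and Lieb both use that norms of operators multiply under
tensor products, a consequence of Minkowski's integral inequality. That
argument treats one vector at a time, and gives nothing for finite $r$. Our
main tool is a replacement for it, valid for any operators.

Let $K_i:L^2(Y_i)\to L^2(X_i)$, $i=1,2$, be bounded, with
$0<C(K_i)<\infty$. Let $F\in L^p(X_1\times X_2)$ and
$G\in L^q(Y_1\times Y_2)$ have unit norms. We slice $F$ along its \emph{first}
variable and $G$ along its \emph{second} one. For $x\in X_1$ and $y\in Y_2$,
set
\begin{equation}\label{eq:slices}
  \bar f(x)=\|F(x,\cdot)\|_p\,,\quad F_x=\frac{F(x,\cdot)}{\bar f(x)}\,,\qquad
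  \bar g(y)=\|G(\cdot,y)\|_q\,,\quad G_y=\frac{G(\cdot,y)}{\bar g(y)}\,,
\end{equation}
where the denominators do not vanish. All these functions have unit norm, so
that
\[
  \varphi(x)=\frac{\|F_xK_2\,\bar g\|_r}{C(K_2)}\leq1\qquad\text{and}\qquad
  \psi(y)=\frac{\|\bar fK_1G_y\|_r}{C(K_1)}\leq1\,.
\]

\begin{thm}\label{thm:tensor}
Let $1\leq p,q<\infty$ and $2\leq r<\infty$, with $\kappa=r/p+r/q-1\geq0$.
Then $C(K_1\otimes K_2)=C(K_1)\,C(K_2)$. More precisely,
\begin{equation}\label{eq:tensor}
  \|F(K_1\otimes K_2)G\|_r\leq C(K_1)\,C(K_2)
  \Bigl(\int_{X_1}\varphi^{p\kappa}\bar f^{\,p}\Bigr)^{\frac1{p(\kappa+1)}}
  \Bigl(\int_{Y_2}\psi^{q\kappa}\bar g^{\,q}\Bigr)^{\frac1{q(\kappa+1)}}.
\end{equation}
\end{thm}

When $\kappa>0$, this shows that the slices of an extremal pair are extremal.
Theorem~\ref{thm:gaussian} then follows from Lieb's device of rotating two
copies of the problem \cite{Lieb}, iterated with the central limit theorem as
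in the work of Geng and Nair \cite{GN}.

To prove \eqref{eq:tensor}, we cut a high tensor power into polynomially many
pieces by the method of types \cite{CK}, in the spirit of the pinching proofs
of trace inequalities \cite{SBT}. On each piece, a trace inequality loses a
factor given by a mutual information. The bounds \eqref{eq:def} for $K_1$ and
$K_2$ gain $r/p+r/q$ times the same quantity.

\subsection{Partition functions and entropy}

Letting $p$ and $r$ grow together in \eqref{eq:HY} gives a bound on heat
traces. Let $V,W:\R^n\to\,]-\infty,+\infty]$ be measurable and bounded below,
and let $\cE(u)=\int V|u|^2dx+\int W|\widehat u|^2d^*\xi$ be the energy of
$H=V(x)+W(D)$. We define $\tau(e^{-H})$ as the supremum of
$\sum_je^{-\cE(e_j)}$ over orthonormal families. This is the usual trace when
$\cE$ is densely defined.

\begin{cor}\label{cor:heat}
Let $t>0$ and $\alpha=t^{-1}\tanh t\in\,]0,1[$. Then
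\begin{equation}\label{eq:heat}
  \tau(e^{-H})\leq(2\sinh t)^{-n}\Bigl((2\tanh t)^n
  \iint e^{-\alpha(V(x)+W(\xi))}\,dx\,d^*\xi\Bigr)^{1/\alpha},
\end{equation}
with equality for $H=t(|x|^2+|D|^2)$.
\end{cor}

The limit $t\to0$ is the Golden--Thompson bound of the quantum partition
function by the classical one.

Now let $\rho$ be a state of unit trace on $\R^n$ and $\widehat\rho$ its
Fourier transform, with densities $\varrho$ and $\widehat\varrho$. Consider
\[
  S_x(\rho)=-\int\varrho\ln\varrho\,dx\,,\qquad
  S_\xi(\widehat\rho)=-\int\widehat\varrho\ln\widehat\varrho\,d^*\xi\,,\qquad
  S(\rho)=-\tau(\rho\ln\rho)\,.
\]
Rumin \cite[Cor.~1.7]{Rumin11} proved that
$S_x+S_\xi\geq-\ln\|\rho\|_\infty$. He asked whether the right side can be
replaced by $S(\rho)$, and checked this on the heat states
$\rho_t=(2\sinh t)^ne^{-t(|x|^2+|D|^2)}$ of the harmonic oscillator
\cite[\S4.5]{Rumin11}. The answer is positive \cite{FL,Rumin12}, but the bound
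is not attained on these states. The same is true of the inequality
$S_x+S_\xi\geq n(1-\ln2)$ of Beckner and Bia\l ynicki-Birula--Mycielski
\cite{Beckner,BBM}. It turns out that Rumin's test states are the minimizers
at every value of $S(\rho)$.

\begin{cor}\label{cor:entropy}
Suppose that $S_x(\rho)$ and $S_\xi(\widehat\rho)$ have finite positive parts.
Then the three entropies are finite. If $t\in\,]0,+\infty]$ is defined by
$S(\rho)=n\bigl(t\coth t-\ln(2\sinh t)\bigr)$, then
\begin{equation}\label{eq:entropy}
  S_x(\rho)+S_\xi(\widehat\rho)\geq n\bigl(1-\ln(2\tanh t)\bigr)\,,
\end{equation}
with equality for $\rho=\rho_t$.
\end{cor}

Here $t=+\infty$ corresponds to $S(\rho)=0$, and $\rho_\infty$ is the ground
state. For mixed states, \eqref{eq:entropy} is strictly stronger than both
previous bounds.

Gaussian optimizers are known in several neighbouring problems. De Palma and
Trevisan \cite{DT} treat the scale invariant entropy inequalities, which
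correspond here to $\alpha=1$. Output entropies of bosonic Gaussian channels
have recently been studied in \cite{OpenAI,BM,GA1,GA2}. The difference in
\eqref{eq:def} is that both weights are arbitrary, so that there is no fixed
Gaussian channel to work with. We use none of these results.

We do not classify the equality cases in \eqref{eq:heat} and
\eqref{eq:entropy}. Nor do our results bear on the best Lieb--Thirring
constant, the other open problem mentioned in \cite{Rumin11}.

\section{The tensor product inequality}

\subsection{A trace inequality and its equality case}

We need the Araki--Lieb--Thirring inequality \cite{LT,Araki}: if $a$ and $b$
are bounded positive operators and $2\leq r<\infty$, then
\begin{equation}\label{eq:ALT}
  \|ab\|_r^r\leq\|a^{r/2}b^{r/2}\|_2^2\,.
\end{equation}
By polar decomposition, it bounds $\|\cA\cB\|_r$ for any bounded operators,
with $a=|\cA|$ and $b=|\cB^*|$. Its equality case, due to Hiai \cite{Hiai} for
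matrices, will only be used in \S\ref{sec:equality}.

\begin{lem}\label{lem:commute}
If $r>2$ and the two sides of \eqref{eq:ALT} are equal and finite, then
$ab=ba$.
\end{lem}

\begin{proof}
We may assume that both sides equal $1$. Let $\sigma_l>0$ be the singular
values of $ab$, with $ab\,e_l=\sigma_lw_l$ for orthonormal families $(e_l)$
and $(w_l)$. On the strip $0\leq\operatorname{Re}z\leq1$, consider
\[
  h(z)=\sum_l\sigma_l^{\,r(1-z/2)}\langle w_l,a^{rz/2}b^{rz/2}e_l\rangle\,,
\]
where the powers of $a$ and $b$ vanish on their kernels. Let
$x=\operatorname{Re}z$. By \eqref{eq:ALT} with the exponent $2/x$, one has
$\|a^{rz/2}b^{rz/2}\|_{2/x}\leq1$, and this is also clear for $x=0$. By
H\"older's inequality, the terms with $l\geq L$ contribute at most
$(\sum_{l\geq L}\sigma_l^r)^{1-x/2}$.

Hence $h$ is continuous on the strip, analytic inside, and $|h|\leq1$. Since
$h(2/r)=1$, it is constant. As $w_l$ and $e_l$ lie in the ranges of $a$ and
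$b$ respectively, we get $1=h(0)=\sum_l\sigma_l^r\langle w_l,e_l\rangle$.
Thus $w_l=e_l$ for all $l$, and $ab$ is self-adjoint.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tensor} on partitions}

Write $C_i=C(K_i)$. We first suppose that
\begin{equation}\label{eq:step}
  F=\sum_{i\in I}\chi_i\bar f\otimes F_i\,,\qquad
  G=\sum_{j\in J}G_j\otimes\chi_j\bar g\,.
\end{equation}
Here $I$ and $J$ are finite, the $\chi_i$ and the $\chi_j$ are the indicator
functions of disjoint sets of finite positive measure in $X_1$ and in $Y_2$,
the functions $\bar f$ and $\bar g$ are constant and positive on these sets,
and the $F_i$ and $G_j$ are bounded and of unit norm. Then
$\alpha_i=\int\chi_i\bar f^{\,p}$ and $\beta_j=\int\chi_j\bar g^{\,q}$ are
probability vectors, and $\varphi$ and $\psi$ take constant values
$\varphi_i$ and $\psi_j$ on the sets. One has
\[
  T:=F(K_1\otimes K_2)G=\sum_{i,j}B_{ij}\otimes A_{ij}\,,\qquad
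  B_{ij}=\chi_i\bar fK_1G_j\,,\quad A_{ij}=F_iK_2\,\bar g\chi_j\,.
\]

\smallskip
\emph{Splitting into types.} For words $\bi\in I^k$ and $\bj\in J^k$, let
$A_{\bi\bj}=\bigotimes_lA_{i_lj_l}$, and define $B_{\bi\bj}$, $\chi_\bi$ and
$\chi_\bj$ likewise. The \emph{type} of $(\bi,\bj)$ is the probability
$\pi$ on $I\times J$ given by $\pi_{ij}=k^{-1}\#\{l\mid(i_l,j_l)=(i,j)\}$.
With $d=|I||J|$, there are at most $(k+1)^d$ types. After reordering the
factors, $T^{\otimes k}=\sum_\pi T_\pi$, where $T_\pi$ is the sum of
$B_{\bi\bj}\otimes A_{\bi\bj}$ over the pairs of type $\pi$.

Fix a type $\pi$, with marginals $\pi'$ on $I$ and $\pi''$ on $J$. Write
$\bi\sim\bj$ if $(\bi,\bj)$ has this type, and set
\[
  A_\bi=\sum_{\bj\sim\bi}A_{\bi\bj}\,,\qquad
  B_\bj=\sum_{\bi\sim\bj}B_{\bi\bj}\,,\qquad
  \cA=\sum_\bi\chi_\bi\otimes A_\bi\,,\qquad
  \cB=\sum_\bj B_\bj\otimes\chi_\bj\,.
\]
Since $A_{\bi\bj}=A_{\bi\bj}\chi_\bj$ and $B_{\bi\bj}=\chi_\bi B_{\bi\bj}$, we
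have $T_\pi=\cA\cB$, the intermediate space being $L^2(X_1^k\times Y_2^k)$.
Both factors are block diagonal, and
\[
  |\cA|^{r/2}|\cB^*|^{r/2}
  =\sum_{\bi,\bj}\bigl(\chi_\bi|B_\bj^*|^{r/2}\bigr)\otimes
  \bigl(|A_\bi|^{r/2}\chi_\bj\bigr)\,.
\]
The terms are orthogonal in the Hilbert--Schmidt class and vanish unless
$\bi\sim\bj$. Therefore \eqref{eq:ALT} gives
\begin{equation}\label{eq:blocks}
  \|T_\pi\|_r^r\leq\sum_{\bi\sim\bj}
  \tau\bigl(\chi_\bi|B_\bj^*|^r\bigr)\,\tau\bigl(\chi_\bj|A_\bi|^r\bigr)\,.
\end{equation}

\smallskip
\emph{Counting.} Let $M$, $M'$ and $M''$ be the numbers of pairs of type
$\pi$, of words $\bi$ of type $\pi'$, and of words $\bj$ of type $\pi''$. The
permutations of the $k$ factors act unitarily, and are transitive on the pairs
of type $\pi$. So each of the two traces in \eqref{eq:blocks} is the same for
all these pairs. A word $\bi$ of type $\pi'$ has $M/M'$ partners $\bj$, and
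the sum of $\tau(\chi_\bj|A_\bi|^r)$ over them is $\|A_\bi\|_r^r$. Hence
\[
  \tau(\chi_\bj|A_\bi|^r)=\frac{M'}M\|A_\bi\|_r^r\,,\quad\text{and similarly}
  \quad\tau(\chi_\bi|B_\bj^*|^r)=\frac{M''}M\|B_\bj\|_r^r\,.
\]
With $S$ the Shannon entropy, the usual bounds on multinomial coefficients
\cite[Chap.~2]{CK} are $M\geq(k+1)^{-d}e^{kS(\pi)}$, $M'\leq e^{kS(\pi')}$ and
$M''\leq e^{kS(\pi'')}$. Thus, for any $\bi\sim\bj$,
\begin{equation}\label{eq:loss}
  \|T_\pi\|_r^r\leq\frac{M'M''}{M}\|A_\bi\|_r^r\|B_\bj\|_r^r
  \leq(k+1)^d\,e^{k\cI}\,\|A_\bi\|_r^r\,\|B_\bj\|_r^r\,,
\end{equation}
where
$\cI=\sum_{i,j}\pi_{ij}\ln\bigl(\pi_{ij}/(\pi_i'\pi_j'')\bigr)$ is the mutual
information of $\pi$.

\smallskip
\emph{Bounding the blocks.} Let $u_{ij}\geq0$ be weights, positive where
$\pi_{ij}>0$. The product $\prod_lu_{i_lj_l}$ is the same for all pairs of
type $\pi$, so that
\[
  A_\bi=\Bigl(\prod_{i,j}u_{ij}^{-k\pi_{ij}}\Bigr)
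  \Bigl(\bigotimes_{l=1}^k\sum_ju_{i_lj}A_{i_lj}\Bigr)
  \sum_{\bj\sim\bi}\chi_\bj\,.
\]
The last factor is a projection, and
$\sum_ju_{ij}A_{ij}=F_iK_2\bigl(\bar g\sum_ju_{ij}\chi_j\bigr)$. We make two
choices.

With $u_{ij}=1$, this last operator has norm $C_2\varphi_i$. With
$u_{ij}^q=\pi_{ij}/(\pi_i'\beta_j)$ for $\pi_i'>0$, the function
$\bar g\sum_ju_{ij}\chi_j$ has unit $L^q$ norm, so the operator has norm at
most $C_2$. Denoting by $D(\cdot\|\cdot)$ the relative entropy, we obtain
\begin{equation}\label{eq:gainA}
  \|A_\bi\|_r^r\leq C_2^{rk}\prod_i\varphi_i^{\,rk\pi_i'}\qquad\text{and}\qquad
  \|A_\bi\|_r^r\leq C_2^{rk}\,e^{-k\frac rq(\cI+D(\pi''\|\beta))}\,.
\end{equation}
In the same way,
\begin{equation}\label{eq:gainB}
  \|B_\bj\|_r^r\leq C_1^{rk}\prod_j\psi_j^{\,rk\pi_j''}\qquad\text{and}\qquad
  \|B_\bj\|_r^r\leq C_1^{rk}\,e^{-k\frac rp(\cI+D(\pi'\|\alpha))}\,.
\end{equation}

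In \eqref{eq:gainA} and \eqref{eq:gainB}, take the geometric mean of the left
and right bounds with weights $\kappa/(\kappa+1)$ and $1/(\kappa+1)$, and
insert the result in \eqref{eq:loss}. Since $r/p+r/q=\kappa+1$, the mutual
information cancels. There remains
\[
  \|T_\pi\|_r\leq(k+1)^{d/r}\Bigl(C_1C_2\;
  \Phi^{\frac1{p(\kappa+1)}}\,\Psi^{\frac1{q(\kappa+1)}}\Bigr)^k,
\]
where, by the inequality of arithmetic and geometric means,
\[
  \Phi=\prod_{\pi_i'>0}
  \Bigl(\frac{\alpha_i\varphi_i^{\,p\kappa}}{\pi_i'}\Bigr)^{\pi_i'}
  \leq\sum_i\alpha_i\varphi_i^{\,p\kappa}\,,\qquad
  \Psi=\prod_{\pi_j''>0}
  \Bigl(\frac{\beta_j\psi_j^{\,q\kappa}}{\pi_j''}\Bigr)^{\pi_j''}
  \leq\sum_j\beta_j\psi_j^{\,q\kappa}\,.
\]
These last bounds do not depend on $\pi$. We sum over the types, use
$\|T^{\otimes k}\|_r=\|T\|_r^k$, take $k$-th roots and let $k\to\infty$. This
proves \eqref{eq:tensor} for the functions \eqref{eq:step}.

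\subsection{General functions}

Any bounded $F\in L^p$ is the limit, in norm and almost everywhere, of a
uniformly bounded sequence of finite combinations of indicator functions of
rectangles. After normalization these are of the form \eqref{eq:step}, and the
same holds for $G$. The corresponding operators converge strongly, and
Schatten norms are lower semicontinuous for this convergence. Hence
$C(K_1\otimes K_2)\leq C_1C_2$. The reverse inequality follows by taking
product functions.

In particular, the left side of \eqref{eq:tensor} is continuous on
$L^p\times L^q$. So is the right side. Indeed, if $F_l\to F$ and $G_l\to G$,
then $\bar f_l\to\bar f$ in $L^p$ and $\bar g_l\to\bar g$ in $L^q$. Along a
subsequence, $F_l(x,\cdot)\to F(x,\cdot)$ in $L^p$ for almost every $x$, so
that $\varphi_l\to\varphi$ almost everywhere on $\{\bar f>0\}$. Since
$0\leq\varphi_l\leq1$, the first integral in \eqref{eq:tensor} converges, and
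likewise the second. This completes the proof of Theorem~\ref{thm:tensor}.

\section{Gaussian kernels}

In this section $K$ and the exponents are as in Theorem~\ref{thm:gaussian}, so
that $\kappa>0$. When $C=C(K)$ is finite, we denote by $\cM$ the set of pairs
$f,g\geq0$ with $\|f\|_p=\|g\|_q=1$ and $\|fKg\|_r=C$.

\subsection{Extremal pairs}

\begin{lem}\label{lem:euler}
Let $(f,g)\in\cM$ and $T=fKg$. Then the states $|T^*|^r$ and $|T|^r$ have
densities $C^rf^p$ and $C^rg^q$.
\end{lem}

\begin{proof}
Let $\nu$ be the measure of $|T^*|^r$, and let $h$ be real and bounded. By
H\"older's inequality for traces,
\[
  C^{2-r}\!\int e^{2th}d\nu=C^{2-r}\tau\bigl(T^*e^{2th}T\,|T|^{r-2}\bigr)
  \leq\|e^{th}T\|_r^2\leq C^2\Bigl(\int e^{pth}f^p\Bigr)^{2/p}
\]
for all real $t$. The extreme terms agree at $t=0$, hence so do their
derivatives. This gives $\int h\,d\nu=C^r\int hf^p$. The proof for $g$ is the
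same.
\end{proof}

\begin{lem}\label{lem:compact}
Suppose that $\operatorname{Re}Q$ is positive definite. Then $C$ is finite and
$\cM$ is not empty. The set of pairs $(f^p,g^q)$ with $(f,g)\in\cM$ is compact
in $L^1\times L^1$, and these probability densities have finite second
moments.
\end{lem}

\begin{proof}
For any kernel $L$, H\"older's inequality gives
\begin{equation}\label{eq:HS}
  \|fLg\|_r\leq\|fLg\|_2\leq\|f\|_p\|g\|_q\,
  \|L\|_{L_x^{2p/(p-2)}(L_y^{2q/(q-2)})}\,.
\end{equation}
So $C$ is finite. Let $f_l,g_l\geq0$ have unit norms, with
$\|f_lKg_l\|_r\to C$. Passing to a subsequence, $f_l^2\to f^2$ weakly in
$L^{p/2}$ and $g_l^2\to g^2$ weakly in $L^{q/2}$, for some $f,g\geq0$.

Let $L(x,y)=\sum_au_a(x)v_a(y)$ be a finite sum, with $u_a$ and $v_a$
continuous and compactly supported. The singular values of $f_lLg_l$ are
continuous functions of the two Gram matrices $(\int f_l^2\,\bar u_au_b)$ and
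$(\int g_l^2\,\bar v_av_b)$. Hence $\|f_lLg_l\|_r\to\|fLg\|_r$. Such kernels
approximate $K$ in the mixed norm of \eqref{eq:HS}, and therefore
$\|fKg\|_r=C$. This forces $\|f\|_p=\|g\|_q=1$. By uniform convexity the weak
convergences are strong, so $f_l^p\to f^p$ and $g_l^q\to g^q$ in $L^1$. This
proves both existence and compactness.

Finally, let $(f,g)\in\cM$ and $T=fKg$. From $|T^*|^r\leq C^{r-2}TT^*$ and
Lemma~\ref{lem:euler} we get
\[
  C^2f(x)^p\leq f(x)^2\int|K(x,y)|^2g(y)^2dy\leq c\,f(x)^2e^{-\delta|x|^2}
\]
for some $c,\delta>0$. As $p>2$, $f$ has Gaussian decay, and so has $g$.
\end{proof}

\subsection{Rotations}

Given $(f,g)$ and $(f',g')$ in $\cM$ and a sign $\varepsilon=\pm1$, set
\begin{equation}\label{eq:rotate}
  F(x_1,x_2)=f\Bigl(\frac{x_1+x_2}{\sqrt2}\Bigr)
  f'\Bigl(\varepsilon\frac{x_1-x_2}{\sqrt2}\Bigr),\qquad
  G(y_1,y_2)=g\Bigl(\frac{y_1+y_2}{\sqrt2}\Bigr)
  g'\Bigl(\varepsilon\frac{y_1-y_2}{\sqrt2}\Bigr).
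\end{equation}
The form $Q(x_1,y_1)+Q(x_2,y_2)$ is invariant under this orthogonal change of
variables. Therefore
\[
  \|F(K\otimes K)G\|_r=\|(fKg)\otimes(f'Kg')\|_r=C^2\,.
\]
Both integrals in \eqref{eq:tensor} must then equal $1$. Since $\kappa>0$,
this means, in the notation \eqref{eq:slices}, that
\begin{equation}\label{eq:closed}
  (F_x,\bar g)\in\cM\qquad\text{and}\qquad(\bar f,G_y)\in\cM
\end{equation}
for almost all $x$ with $\bar f(x)>0$ and almost all $y$ with $\bar g(y)>0$.

Let $U,U',Z,Z'$ be independent random vectors with densities
$f^p,f'^p,g^q,g'^q$. Then $\bar f^{\,p}$ is the density of
$(U+\varepsilon U')/\sqrt2$, and $\bar g^{\,q}$ that of
$(Z-\varepsilon Z')/\sqrt2$.

\subsection{Proof of Theorem~\ref{thm:gaussian}}

Suppose first that $\operatorname{Re}Q$ is positive definite, and take
$(f',g')=(f,g)\in\cM$ and $\varepsilon=1$. By the first part of
\eqref{eq:closed}, there is a pair in $\cM$ whose second density is that of
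$(Z-Z')/\sqrt2$. This vector is symmetric, with finite and non-degenerate
covariance. Iterating, we obtain pairs in $\cM$ whose second densities are
those of the normalized sums of $2^k$ independent copies of it. By the central
limit theorem and Lemma~\ref{lem:compact}, $\cM$ contains a pair $(f,g)$ in
which $g$ is a centered Gaussian.

We start again from this pair, with $\varepsilon=-1$. Now $G=g\otimes g$, so
$G_y=g$, and the second part of \eqref{eq:closed} gives $(\bar f,g)\in\cM$,
where $\bar f^{\,p}$ is the density of $(U-U')/\sqrt2$. The same iteration
leaves $g$ unchanged, and produces a pair of centered Gaussians in $\cM$.

In the general case, let $C_0$ be the supremum over centered Gaussians, and
let $K_\delta=e^{-\delta|x|^2}Ke^{-\delta|y|^2}$ for $\delta>0$. Multiplying a
centered Gaussian by $e^{-\delta|x|^2}$ gives a centered Gaussian of smaller
norm. So the first case shows that $C(K_\delta)\leq C_0$. For bounded $f$ and
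$g$, the operators $fK_\delta g$ converge strongly to $fKg$ as $\delta\to0$.
Hence $C(K)\leq C_0$, as needed.

\section{The Fourier transform}

We now take $K(x,\xi)=e^{ix\cdot\xi}$, acting on $L^2(d^*\xi)$, with $q=p$ and
$2<p<r<\infty$. The condition \eqref{eq:range} holds, and the constant factor
in $d^*\xi$ plays no role in the previous section.

\subsection{Proof of the inequality in Theorem~\ref{thm:fourier}}
\label{sec:constant}

By Theorem~\ref{thm:gaussian}, it is enough to consider
$f=e^{-\langle Ax,x\rangle/2}$ and $g=e^{-\langle B\xi,\xi\rangle/2}$. A
linear change of $x$, with the dual change of $\xi$, preserves
$\|f(x)g(D)\|_r$ and $\|f\|_p\|g\|_p$. We may thus assume that
\[
  A=\operatorname{diag}(\tanh s_l)\,,\qquad
  B=\operatorname{diag}(\sinh s_l\cosh s_l)\,,
\]
where the $\sinh^2s_l$ are the eigenvalues of $AB$. The problem is then a
product of one-dimensional ones. On $\R$, Mehler's formula can be written
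\[
  e^{-(\tanh s)x^2/2}\;e^{-(\sinh s\cosh s)D^2}\;e^{-(\tanh s)x^2/2}
  =e^{-s(x^2+D^2)}\,.
\]
So $f(x)g(D)$ has singular values $e^{-(k+1/2)s}$, $k\geq0$, and
\[
  \|f(x)g(D)\|_r^r=\frac1{2\sinh(rs/2)}\,,\qquad\text{while}\qquad
  \|f\|_p^p\,\|g\|_p^p=\frac1{p\sinh s}\,.
\]
The ratio to be maximized is therefore the right side of \eqref{eq:constant},
seen as a function of $s>0$. Its derivative has the sign of
$2\tanh(rs/2)-p\tanh s$. The quotient $\tanh(rs/2)/\tanh s$ decreases strictly
from $r/2$ to $1$, since its logarithmic derivative is
$r/\sinh(rs)-2/\sinh(2s)<0$. Hence there is a unique maximum, at the value of
$s$ given in the statement. This proves \eqref{eq:HY}, and shows that a pair
of centered Gaussians is extremal exactly when
$AB=(\sinh s)^2\,\mathrm{Id}$.

The same ratio tends to $1$ as $s\to0$ if $r=p$, and as $s\to\infty$ if $p=2$.
It is unbounded if $r<p$ or $p<2$. Dilations exclude different exponents for
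$f$ and $g$. This justifies the claims made after Theorem~\ref{thm:fourier}.

\subsection{Equality case}\label{sec:equality}

Translating $f$ or $g$ does not change the singular values of $f(x)g(D)$. It
remains to show that every $(f,g)\in\cM$ is a pair of translated Gaussians.

We use \eqref{eq:rotate} with $\varepsilon=1$, taking for $(f',g')$ the
Gaussian extremal pair with $A=\mathrm{Id}$. Then $\bar f^{\,p}$ and
$\bar g^{\,p}$ are convolutions with Gaussians, so $\bar f$ and $\bar g$ are
smooth, bounded and positive. By H\"older's inequality, $F_x^2$ and $G_y^2$
have all exponential moments.

\smallskip
\emph{A commutation relation.} Consider the bounded decomposable operators
\[
  \cA=\int^\oplus F_xK\bar g\;dx\qquad\text{and}\qquad
  \cB=\int^\oplus\bar fKG_y\;d^*y\,.
\]
The first is defined on $L^2(dx\,d^*y)$ and acts on the second variable. The
other takes its values in this space and acts on the first variable. One has
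$\cA\cB=F(K\otimes K)G$. Indeed, after cutting $F$ and $G$ off to sets where
$F/\bar f$ and $G/\bar g$ are bounded, this only expresses that $\bar f(x)$
commutes with $1\otimes K$, and $\bar g(y)$ with $K\otimes1$. The cut-off is
removed by strong convergence. In particular $\|\cA\cB\|_r^r=C^{2r}$.

Let $P_x(y,y')$ and $R_y(x,x')$ be the kernels of the Hilbert--Schmidt
operators $|F_xK\bar g|^{r/2}$ and $|(\bar fKG_y)^*|^{r/2}$. Then
$|\cA|^{r/2}|\cB^*|^{r/2}$ has kernel $P_x(y,y')R_{y'}(x,x')$. By
\eqref{eq:closed} and Lemma~\ref{lem:euler}, almost everywhere,
\[
  \int|P_x(y,y')|^2d^*y=C^r\bar g(y')^p\qquad\text{and}\qquad
  \int|R_{y'}(x,x')|^2dx'=C^r\bar f(x)^p\,.
\]
Hence $\bigl\||\cA|^{r/2}|\cB^*|^{r/2}\bigr\|_2^2=C^{2r}$, and equality holds
in \eqref{eq:ALT}. By Lemma~\ref{lem:commute}, $\cA^*\cA$ and $\cB\cB^*$
commute.

\smallskip
\emph{Solving it.} The fibres of these two operators have kernels
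$\bar g(y)\,m_x(y-y')\,\bar g(y')$ and $\bar f(x)\,n_y(x-x')\,\bar f(x')$,
where
\[
  m_x(\zeta)=\int F_x(u)^2e^{-iu\cdot\zeta}du\,,\qquad
  n_y(z)=\int G_y(v)^2e^{iv\cdot z}d^*v\,.
\]
These functions are smooth in all variables, since the dependence on $x$ or
$y$ can be moved to the Gaussian factor by a change of variable. They are
positive at $\zeta=0$ and $z=0$. Testing the commutation relation on compactly
supported functions gives
\[
  m_x(y-y')\,n_{y'}(x-x')=n_y(x-x')\,m_{x'}(y-y')\,.
\]
Take logarithms near $x=x'$, $y=y'$, and apply $\partial_{x_a}\partial_{y_b}$
at such a point. We find
\[
  \partial_{x_a}\partial_{\zeta_b}\ln m_x(\zeta)\big|_{\zeta=0}
  =\partial_{y_b}\partial_{z_a}\ln n_y(z)\big|_{z=0}\,.
\]
The left side depends only on $x$ and the right side only on $y$, so both are
constant. Thus the barycentre of the measure $F_x(u)^2du$, which is
$i\nabla_\zeta\ln m_x(0)$, is an affine function of $x$.

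Now $F(x,u)^2$ is proportional to
$f\bigl((x+u)/\sqrt2\bigr)^2e^{-|x-u|^2/2}$. Substituting
$v=(x+u)/\sqrt2$, we see that this barycentre is
\[
  \sqrt2\,(\nabla\ln L)(2\sqrt2\,x)-x\,,\qquad\text{with}\quad
  L(w)=\int f(v)^2e^{-|v|^2+w\cdot v}dv\,.
\]
So $\ln L$ is a quadratic polynomial. By injectivity of the Laplace transform,
$f^2e^{-|v|^2}$ is a multiple of a Gaussian density. Hence $f$ is the
exponential of a quadratic polynomial, and since $f\in L^p$ it is a translated
Gaussian. The same argument applies to $g$. This ends the proof of
Theorem~\ref{thm:fourier}.

\subsection{Proof of Corollary~\ref{cor:orthonormal} and illustration}

By approximation we may take $f$ bounded. Let
$\sigma=\sum_j\lambda_j\Pi_{u_j}$. For bounded $g\geq0$ with $\|g\|_p=1$,
\[
  \int g^2\sum_j\lambda_j|\widehat{fu_j}|^2\,d^*\xi
  =\tau\bigl(\sigma\,|g(D)f|^2\bigr)
  \leq\|\sigma\|_{r/(r-2)}\,\|g(D)f\|_r^2\,.
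\]
The corollary follows from \eqref{eq:HY} by duality in $g^2$. Equality holds
when $(f,g)$ is a Gaussian extremal pair and $\sigma=|g(D)f|^{r-2}$.

As an illustration, let $m$ be an integer and $1<a<m$. Split each function
below into two factors of equal modulus, and use H\"older's inequality for
traces with \eqref{eq:HY}. This gives a sharp bound for cyclic oscillatory
integrals,
\[
  \bigl|\tau\bigl(f_1(x)g_1(D)\cdots f_m(x)g_m(D)\bigr)\bigr|
  \leq C_{2a,2m}^{\,2mn}\prod_{l=1}^m\|f_l\|_a\|g_l\|_a\,,
\]
with equality for the squares of an extremal pair. For $m=2$ and $a=3/2$,
formula \eqref{eq:constant} gives $C_{3,4}^4=(3^{1/6}2^{-1/3})^5$. This is the
fifth power of Beckner's constant for $L^{3/2}(\R)$, in agreement with what
the sharp Young and Hausdorff--Young inequalities yield in this case.

\section{Entropy bounds}

\subsection{Proof of Corollary~\ref{cor:heat}}

We may assume that $e^{-\alpha V}$ and $e^{-\alpha W}$ are integrable. For
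$0<s<t$, choose
\[
  r=\frac{2t}s\qquad\text{and}\qquad p=\frac{2\tanh t}{\tanh s}\,.
\]
Then $2<p<r$, and $s$ is the parameter of Theorem~\ref{thm:fourier}. Moreover
$p/r$ decreases to $\alpha$ as $s\to0$. The functions $f=e^{-V/r}$ and
$g=e^{-W/r}$ are bounded and belong to $L^p$. Let
$\sigma_1\geq\sigma_2\geq\cdots$ be the singular values of $f(x)g(D)$. We
claim that, for any orthonormal $e_1,\dots,e_k$,
\begin{equation}\label{eq:major}
  -\frac1r\sum_{j=1}^k\cE(e_j)\leq\sum_{j=1}^k\ln\sigma_j\,.
\end{equation}

Recall Segal's inequality $\|e^{A+B}\|_\infty\leq\|e^Ae^B\|_\infty$ for
bounded self-adjoint operators \cite[\S X.9]{RS}. For $\delta>0$, let
$a=f(x)+\delta$ and $b=g(D)+\delta$. We apply Segal's inequality on the $k$-th
exterior power, to the logarithms of $\Lambda^ka$ and $\Lambda^kb$, and test
on $e_1\wedge\dots\wedge e_k$. This gives
\[
  -\frac1r\sum_j\cE(e_j)\leq\sum_j\langle e_j,(\ln a+\ln b)e_j\rangle
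  \leq\ln\|\Lambda^k(ab)\|_\infty\,.
\]
As $\delta\to0$, the last norm tends to $\sigma_1\cdots\sigma_k$, which proves
\eqref{eq:major}.

Since \eqref{eq:major} also holds for every subfamily, the numbers
$-\cE(e_j)$ of finite value are weakly majorized by the $r\ln\sigma_j$. The
exponential is convex and increasing, so
$\sum_je^{-\cE(e_j)}\leq\sum_j\sigma_j^r$. By \eqref{eq:HY} and
$p\sinh s=2\tanh t\cosh s$, we obtain
\[
  \tau(e^{-H})\leq(2\sinh t)^{-n}\Bigl((2\tanh t\cosh s)^n
  \iint e^{-\frac pr(V+W)}dx\,d^*\xi\Bigr)^{r/p}.
\]
Letting $s\to0$ gives \eqref{eq:heat}, by dominated convergence. For
$H=t(|x|^2+|D|^2)$, the trace is $(2\sinh t)^{-n}$ and the integral in
\eqref{eq:heat} is $(2\alpha t)^{-n}=(2\tanh t)^{-n}$, so equality holds.

\subsection{Proof of Corollary~\ref{cor:entropy}}

Let $t>0$ be arbitrary, $\alpha=t^{-1}\tanh t$ and $M\geq1$. We apply
Corollary~\ref{cor:heat} to
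\[
  V=-\alpha^{-1}\ln\min(\varrho,M)\qquad\text{and}\qquad
  W=-\alpha^{-1}\ln\min(\widehat\varrho,M)\,.
\]
The integral in \eqref{eq:heat} is then at most $1$. Write
$\rho=\sum_j\lambda_j\Pi_{e_j}$ with $\lambda_j>0$. By hypothesis,
\[
  \sum_j\lambda_j\cE(e_j)=\int V\,d\nu_\rho+\int W\,d\nu_{\widehat\rho}
\]
is finite. By concavity of the logarithm,
\[
  S(\rho)-\sum_j\lambda_j\cE(e_j)\leq\ln\sum_je^{-\cE(e_j)}
  \leq-n\ln(2\sinh t)+\frac n\alpha\ln(2\tanh t)\,.
\]
In particular $S(\rho)$ is finite. As $M\to\infty$, the quantities
$\alpha\int V\,d\nu_\rho$ and $\alpha\int W\,d\nu_{\widehat\rho}$ decrease to
$S_x(\rho)$ and $S_\xi(\widehat\rho)$. These entropies are therefore finite,
and for every $t>0$,
\begin{equation}\label{eq:tangent}
  S_x(\rho)+S_\xi(\widehat\rho)\geq
  \frac{\tanh t}t\bigl(S(\rho)+n\ln(2\sinh t)\bigr)-n\ln(2\tanh t)\,.
\end{equation}

The function $t\coth t-\ln(2\sinh t)$ has derivative $-t/\sinh^2t$, and
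decreases from $+\infty$ to $0$. If $S(\rho)>0$, we choose $t$ as in the
statement, and \eqref{eq:tangent} becomes \eqref{eq:entropy}. If $S(\rho)=0$,
we let $t\to\infty$. Finally, the computation from Mehler's formula in
\cite[\S4.5]{Rumin11} gives
\[
  S(\rho_t)=n\bigl(t\coth t-\ln(2\sinh t)\bigr)\,,\qquad
  S_x(\rho_t)+S_\xi(\widehat{\rho_t})=n\bigl(1-\ln(2\tanh t)\bigr)\,,
\]
so these states give equality. The two previously known bounds,
$S_x+S_\xi\geq S(\rho)$ and $S_x+S_\xi\geq n(1-\ln2)$, are the limits $t\to0$
and $t\to\infty$ of \eqref{eq:tangent}.

\end{document}
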